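\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theo}{Theorem}
\newtheorem{Lemm}{Lemma}[section]
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newcommand{\pf}{\noindent{\bf Proof}\ }
\newcommand{\df}{\medskip\noindent{\bf Definition}\ }
\newcommand{\nt}{\medskip\noindent{\bf Notation}\ }
\newcommand{\rem}{\medskip\noindent{\bf Remark}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{{\cal E}}
\newcommand{\B}{{\cal B}}
\newcommand{\D}{{\cal D}}
\newcommand{\F}{{\cal F}}
\newcommand{\OO}{{\cal O}}
\newcommand{\trd}{\operatorname{tr.d.}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\acl}{\operatorname{acl}}
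\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Exponential-algebraic closedness\\ of the complex numbers up to torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\C^{(2)}_{\exp}$ be the structure made of two copies of the complex field and the map $\exp$ from the first to the second. Zilber [Z1] constructed abstract analogues of it which are exponentially-algebraically closed and {\bf quasi-minimal}: a definable subset of a sort is countable or has countable complement. Theorem 1 of [Z1] axiomatises closedness. By its corollary, the complex numbers belong to Zilber's class exactly when a weak form of Schanuel's conjecture holds and
$$\exp(V)\cap W\neq\emptyset \eqno(*)$$
for every normal free pair of varieties $V\subseteq\C^n$, $W\subseteq(\C^\times)^n$. The one-sorted form of $(*)$ is the {\em Exponential-Algebraic Closedness conjecture} [Z2]: every free and rotund variety $X\subseteq\C^n\times(\C^\times)^n$ meets the graph $\Gamma$ of $\exp$. Bays and Kirby [BK] proved that it implies the quasi-minimality of the complex exponential field.

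The conjecture is open; see [As] for a recent account. Write $V$ for the closure of the projection of $X$ to $\C^n$. The conjecture is known when $V=\C^n$ (Brownawell and Masser [BM], see also [AKM]), when $V$ is a curve (Mantova and Masser [MM]), and hence for $n\le2$. Gallinaro [G] proved $(*)$ for linear $V$, which led to the quasi-minimality of complex powers [GK]. Kirby [K2] proved the conjecture with $\exp$ taken modulo a {\em dense} subgroup of $\C^\times$. Density makes the problem local. It is no longer local modulo roots of unity, since the equations $|w_j|=|e^{z_j}|$ then have to be solved exactly.

We prove that $(*)$ holds up to torsion for all pairs (Theorem~\ref{torsion}).

\medskip
{\em For every normal pair $(V,W)$ there are $z\in V$ and a tuple $u$ of roots of unity with $u\exp(z)\in W$. The points so obtained are Zariski dense in $V\times W$.}
\medskip

The roots of unity can be replaced by any non-discrete subgroup of $\C^\times$, and $W$ may vary with $z$. This gives an unconditional counterpart, for the complex numbers, of the quasi-minimality theorem of [Z1] (Theorem~\ref{qm}).

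\medskip
{\em The two-sorted complex exponential structure, with $\exp$ taken modulo roots of unity, is quasi-minimal.}
\medskip

We also obtain exact solutions (Theorems~\ref{exact} and~\ref{three}). Call $V$ non-degenerate if its images under all rational linear maps have the largest possible dimension.

\medskip
{\em If $V$ is non-degenerate and $\dim X\ge n$, then $X$ meets $\Gamma$.}

\medskip
{\em The Exponential-Algebraic Closedness conjecture holds for $n\le3$.}
\medskip

The first of these contains the existence theorems of [BM] and [MM]. It applies to every hypersurface $V$ that is not a cylinder in a rational direction, and to a very general linear transform of any $V$. For example it covers the system $e^x+e^{x^2-y^2}=x$, $e^y+e^{x^2-y^2}=-y$, mentioned in [MM] as typical of the next case. For the second we settle the question of Zariski density for $n=2$ raised in [MM].

These results fall short of the full conjecture. For degenerate $V$ and $n\ge4$ we do not remove the roots of unity from $(*)$, and we do not prove that $\C^{(2)}_{\exp}$ itself is quasi-minimal. In particular the theorems of [G] and [K2] are not special cases of ours.

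The method is as follows. If $\Gamma$ stayed polynomially far from $X$, Skoda's division theorem would make a certain Koszul complex exact. Its terms are sheaves of distributions on a compactification of $W$. We filter it by the supports of the distributions, and find that normality is just the inequality needed to show that it has non-zero cohomology. So approximate solutions always exist, and we then pass to true ones.

Several ideas are borrowed. The filtration imitates the coherent-constructible correspondence of Bondal and [FLTZ]. Lemma~\ref{van} is a form of the generic vanishing of Green and Lazarsfeld [GL], in the style of [EV]. Division by exponential polynomials in the Paley--Wiener algebra goes back to Ehrenpreis and to Berenstein and Yger [BY]. Section 7 adapts the argument of [BK, Section 11] to two sorts.

\section{Definitions and notation}

\nt $G=G_n$ is the group $\C^n\times(\C^\times)^n$, written multiplicatively, with identity ${\bf 1}$. We regard it as an open subset of $\PP^{2n}$, on which it acts linearly. Subvarieties of $G$ are closed in $G$. For $u\in(\C^\times)^n$ put
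$$\Gamma_u=\{(z,ue^z):z\in\C^n\},\qquad \Gamma=\Gamma_{(1,\dots,1)}.$$
For a subspace $U\subseteq\Q^n$, let $z_U$ be the tuple of the $m\cdot z$ and $w_U$ the tuple of the $w^m$, where $m$ runs through a basis of $U\cap\Z^n$. The closures of the images of $V\subseteq\C^n$ and $W\subseteq(\C^\times)^n$ under these maps are $V_U$ and $W_U$.

\df Let $X\subseteq G$ be irreducible with generic point $(z,w)$. The locus $V$ of $z$ is the {\bf additive projection} of $X$. We say that $X$ is {\bf free} if $m\cdot z\notin\C$ and $w^m\notin\C$ for all non-zero $m\in\Z^n$. It is {\bf rotund} if $\trd(z_U,w_U/\C)\ge\dim U$ for all $U$, and {\bf fibrewise normal} if
$$\trd(z_U/\C)+\trd(w_U/\C(z))\ge\dim U\quad\mbox{for all }U.$$
For $X=V\times W$ the last two conditions both read $\dim V_U+\dim W_U\ge\dim U$, which is the definition of a {\bf normal pair} in [Z1]. We call $V$ {\bf non-degenerate} if $\dim V_U=\min(\dim V,\dim U)$ for all $U$.

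\df The {\bf distance} from $g\in G$ to $X$ is the Fubini--Study distance $\eta_X(g)$ from ${\bf 1}$ to $g^{-1}X$. It is a bounded semialgebraic function of $g$, and $\eta_{hX}(hg)=\eta_X(g)$.

\medskip
We use three standard facts.

\medskip
(A) {\em Ax's theorem} [Ax]. If $f_1,\dots,f_l$ ($l\ge1$) are holomorphic germs in one variable, $\Q$-linearly independent modulo constants, then $\trd(f,e^f/\C)\ge l+1$.

\medskip
(B) {\em O-minimality} [DM]. The structures $\R_{\rm an}$ and $\R_{\rm an,exp}$ are o-minimal. In $\R_{\rm an}$, definable sets are finite unions of connected analytic manifolds, and definable functions of one variable are polynomially bounded. In a definable family of subsets of a cube in $\R^n$, a member containing no ball of radius $\rho$ has volume $O(\rho)$. (It lies within $\rho$ of its boundary, to which [YC, Chapter 5] applies.)

\medskip
(C) {\em Limits of cycles} [C]. The effective cycles of dimension $r$ and given degree in $\PP^{2n}$ form a projective variety, on which the support varies continuously. Suppose that $X_k\to X_\infty$, $u_k\to u$, and that $X_\infty\cap\Gamma_u$ has dimension $r-n$ at a point $y$. Then the sets $X_k\cap\Gamma_{u_k}$ have points tending to $y$.

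\begin{Lemm}\label{thin}
Let $Y\subseteq G$ be analytic of dimension at most $r$, and let $\lambda\in\C^\times$. For almost all $\theta\in\R^n$, the set $Y\cap\Gamma_u$ with $u=e^{\lambda\theta}$ is empty or has dimension at most $r-n$.
\end{Lemm}
\pf Partition $Y$ into countably many complex manifolds on which the map $(z,w)\mapsto we^{-z}$ has constant rank. Those of rank $n$ meet each $\Gamma_u$ in dimension at most $r-n$. The images of the others are covered by countably many complex manifolds of dimension less than $n$. Such a manifold contains $e^{\lambda\theta}$ only for a null set of real $\theta$. \qed

\section{A sheaf of distributions}

In this section $K\supseteq\C$ is an algebraically closed field, $z\in K^n$, and $\bar W$ is a smooth irreducible projective variety over $K$. We are given $w_1,\dots,w_n\in K(\bar W)^\times$ whose zeros and poles lie on a simple normal crossing divisor $\sum D_i$. For $\xi\in\R^n$ write
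$$D(\xi)=\sum_j\xi_j\dv w_j=\sum_iv_i(\xi)D_i.$$
The $v_i$ are linear forms with integer coefficients.

\df The hyperplanes on which some $v_i$ or some coordinate $\xi_j$ equals an integer cut $\R^n$ into {\bf cells}. These are bounded, relatively open, rational convex polytopes, and $\Z^n$ permutes them freely with finitely many orbits. For a cell $S$, let $U(S)\subseteq\Q^n$ be the space of rational directions in $S$. Put $E_S=\lfloor D(\xi)\rfloor$ for any $\xi\in S$.

\medskip
Thus $f$ is a local section of $\OO(E_S)$ exactly when $\dv f+D(\xi)\ge0$ locally for all $\xi\in\bar S$. In particular $E_{S'}\ge E_S$ for a face $S'$ of $S$. Also $E_{S+m}=E_S+\dv w^m$.

\nt $\E$ is the convolution algebra of compactly supported distributions on $\R^n$, and $\E(\Pi)$ is the space of those supported in $\Pi$. We identify $\mu\in\E$ with the entire function $t\mapsto\langle\mu,e^{\xi\cdot t}\rangle$. Then convolution is multiplication, $\E(\{0\})=\C[t]$, and multiplication by $e^{m\cdot t}$ is translation by $m$. Put
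$$\D_S=\E(\bar S)/\E(\partial S),\qquad \F=K(\bar W)\otimes_{\C[\Z^n]}\E,$$
where $m\in\Z^n$ acts by $w^m$ on the left factor and by $e^{m\cdot t}$ on the right.

\medskip
We need two properties of distributions. First, an element of $\E$ supported in a finite union of closed cells is a sum of elements supported in those cells, since polyhedra are regularly situated [M, Chapter VII]. Second, an element supported in an affine subspace is uniquely a finite sum of transversal derivatives of distributions on that subspace, and its support is the union of theirs [H, Theorem 2.3.5].

\df $\B^k$ is the subsheaf of the constant sheaf $\F$ on $\bar W$ (in the Zariski topology) generated by the images of $\OO(E_S)\otimes_\C\E(\bar S)$ for all cells with $\dim S\le k$. Put $\B^{-1}=0$ and $\B=\B^n$. These are sheaves of $K[t]$-modules.

\begin{Lemm}\label{B}
(i) The stalk $\B_x$ is spanned by the $f\otimes\mu$ such that $\dv f+D(\xi)\ge0$ near $x$ for all $\xi$ in the support of $\mu$. It is a subring of $\F$.

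(ii) $\B^k/\B^{k-1}\cong\bigoplus_S\OO(E_S)\otimes_\C\D_S$, the sum being over representatives of the $k$-dimensional cells modulo $\Z^n$.
\end{Lemm}
\pf (i) The set $\Pi(f)$ of $\xi$ with $\dv f+D(\xi)\ge0$ near $x$ is a union of closed cells. So the first property of distributions gives the description of $\B_x$. It is a ring because $\Pi(f)+\Pi(f')\subseteq\Pi(ff')$.

(ii) Let $\E^k$ consist of the distributions supported on the $k$-skeleton. By the same property, $\E^k/\E^{k-1}$ is the direct sum of the $\D_S$ over all $k$-cells. This is a free $\C[\Z^n]$-module. So the $\E^k$ induce a filtration of $\F$ with
$$\F^k/\F^{k-1}=\bigoplus_SK(\bar W)\otimes_\C\D_S,$$
the sum being over representatives. The natural map from $\bigoplus_S\OO(E_S)\otimes\D_S$ to $\B^k/\B^{k-1}$ is well defined because $E_{S'}\ge E_S$ for faces, and it is onto. It is injective because its composition with the map to $\F^k/\F^{k-1}$ is injective. \qed

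\begin{Lemm}\label{van}
$H^j(\bar W,\OO(E_S))=0$ for $j<\trd(w_{U(S)}/K)$.
\end{Lemm}
\pf Take a rational $\xi\in S$ and put $\Delta=D(\xi)-E_S$. This divisor has simple normal crossing support and coefficients in $[0,1)$, and $\Delta\sim_\Q-E_S$. If $v_i$ does not vanish on $U(S)$, then it is non-constant on $S$, so $v_i(\xi)\notin\Z$ and $D_i$ occurs in $\Delta$. Hence the functions $w_{U(S)}$ have their poles in the support of $\Delta$.

It is now enough to prove the following, by induction on $\dim\bar W$. If $\Delta\sim_\Q-E$ is such a divisor, and $e\ge1$ algebraically independent functions have their poles in its support, then $H^j(\OO(E))=0$ for $j<e$.

If $e=\dim\bar W$ then $\Delta$ is big, so $\Delta\sim_\Q A+F$ with $A$ ample and $F$ effective. Then
$$-E\sim_\Q\epsilon A+\bigl((1-\epsilon)\Delta+\epsilon F\bigr),$$
and for small rational $\epsilon>0$ the divisor in brackets has trivial multiplier ideal. By the Kawamata--Viehweg--Nadel theorem [L, Theorem 9.4.8], $H^i(\OO(K_{\bar W}-E))=0$ for $i>0$. Serre duality gives the claim.

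If $e<\dim\bar W$, take a general hypersurface section $Y$ of large degree. The hypotheses pass to $Y$. We have $H^j(\OO(E-Y))=0$ for $j<\dim\bar W$, so $H^j(\OO(E))$ embeds in $H^j(\OO_Y(E))$ for $j<e$. The latter vanishes by induction. \qed

\begin{Lemm}\label{tor}
Let $t$ act on $K$ by $z$, and put $U=U(S)$. Then $\Tor_i^{\C[t]}(K,\D_S)=0$ for $i>\dim U-\trd(z_U/\C)$.
\end{Lemm}
\pf The linear forms $t_U$ act by differentiation along $S$. By the second property of distributions, $\D_S=\C[t]\otimes_{\C[t_U]}N$ for some $\C[t_U]$-module $N$. So the group in question is $\Tor_i^{\C[t_U]}(K,N)$. Now $K$ is a module over the localisation of $\C[t_U]$ at the kernel of $t_U\mapsto z_U$. This is a regular local ring of dimension $\dim U-\trd(z_U/\C)$, so the flat dimension of $K$ over $\C[t_U]$ is at most that number. \qed

\begin{Prop}\label{nonvan}
Suppose that $\trd(z_U/\C)+\trd(w_U/K)\ge\dim U$ for all $U\subseteq\Q^n$. Then for some $x\in\bar W$ the elements $t_1-z_1,\dots,t_n-z_n$ do not generate the unit ideal of $\B_x$.
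\end{Prop}
\pf Let $\Kos$ denote the Koszul complex on these elements, placed in degrees $-n,\dots,0$. The homology of $\Kos(K\otimes_\C\D_S)$ is $\Tor^{\C[t]}_*(K,\D_S)$. Hence
$$\HH^p\bigl(\bar W,\Kos(\OO(E_S)\otimes_\C\D_S)\bigr)=\bigoplus_{j-i=p}H^j(\bar W,\OO(E_S))\otimes_K\Tor_i^{\C[t]}(K,\D_S).$$
By Lemmas~\ref{van} and~\ref{tor}, a non-zero summand has
$$j-i\ \ge\ \trd(w_U/K)+\trd(z_U/\C)-\dim U\ \ge\ 0,\qquad U=U(S).$$
So $\HH^{-1}(\Kos(\B/\B^0))=0$ by Lemma~\ref{B}(ii), and $\HH^0(\Kos\B^0)$ embeds in $\HH^0(\Kos\B)$. The cell $S=\{0\}$ has $E_S=0$ and $\D_S=\C[t]$, so it contributes a direct summand $H^0(\bar W,\OO)=K$ to $\HH^0(\Kos\B^0)$. Therefore $\Kos\B$ is not exact. It would be exact if the $t_j-z_j$ generated the unit ideal of every stalk. \qed

\section{Approximate solutions}

\begin{Lemm}\label{chow}
Let $X\subseteq G$ be irreducible. There are a finite set $M\subseteq\Z^n$, finitely many polynomials $P_i=\sum_{m\in M}p_{im}(z)w^m$ vanishing on $X$, and $c,N>0$ such that on $G$
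$$\max_i|P_i(z,w)|\ \ge\ c\,(1+|z|)^{-N}\,\eta_X(z,w)^N\max_{m\in M}|w^m|.$$
\end{Lemm}
\pf The group $G$ acts linearly on Chow forms. So for $g=(z,w)$ the closure of $g^{-1}X$ has a Chow form
$$C_g=\sum_{m\in M}w^m\,T(z)C_m.$$
Here the $C_m$ are non-zero vectors in distinct weight spaces of the torus. The matrix $T(z)$ is polynomial in $z$, preserves the weight spaces, and has inverse $T(-z)$. Hence $\|C_g\|\ge c(1+|z|)^{-N}\max_M|w^m|$.

A cycle passes through ${\bf 1}$ exactly when its Chow form $C$ vanishes on all tuples of hyperplanes through ${\bf 1}$. This is a finite system of linear equations $\lambda_i(C)=0$. On the compact Chow variety, $\max_i|\lambda_i(C)|/\|C\|$ and the distance from ${\bf 1}$ to the cycle are continuous semialgebraic functions with the same zeros. By the \L ojasiewicz inequality the first is at least a constant times a power of the second. Put $P_i(g)=\lambda_i(C_g)$. \qed

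\begin{Prop}\label{approx}
Let $X$ be fibrewise normal, and let $q$ be a polynomial not vanishing identically on its additive projection. Then there are no $c,N>0$ such that
$$\eta_X(t,e^t)\ge c\,|q(t)|\,(1+|t|)^{-N}\quad\mbox{for all }t\in\C^n.$$
\end{Prop}
\pf Suppose there are. Take $M$ and the $P_i$ from Lemma~\ref{chow}, and put $h(t)=\max_{m\in M}\re(m\cdot t)$ and $|P|^2=\sum|P_i(t,e^t)|^2$. After replacing $q$ by a power and changing the constants,
$$c\,|q(t)|\,(1+|t|)^{-N}e^{h(t)}\ \le\ |P|\ \le\ c^{-1}(1+|t|)^Ne^{h(t)}.$$

Put $l=n+2$. Skoda's theorem [S] says that if $f$ is entire, $\varphi$ is plurisubharmonic and $\int|f|^2|P|^{-2l}e^{-\varphi}<\infty$, then $f=\sum g_iP_i(t,e^t)$ for entire functions $g_i$ with $\int|g_i|^2|P|^{-2(l-1)}e^{-\varphi}<\infty$. For each $m\in M$ it applies to $f=q^le^{l\,m\cdot t}$, with $\varphi$ a large multiple of $\log(1+|t|^2)$. By the mean value inequality,
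$$|g_i(t)|\le C(1+|t|)^{N'}e^{(l-1)h(t)}.$$
By the Paley--Wiener--Schwartz theorem [H, Theorem 7.3.1], $g_i\in\E((l-1)\Pi)$, where $\Pi$ is the convex hull of $M$. Thus in $\E$ we have
\begin{equation}\label{bez}
q(t)^l=\sum_i g'_i\cdot e^{-m\cdot t}P_i(t,e^t),\qquad g_i'\in\E\bigl((l-1)(\Pi-m)\bigr).
\end{equation}

Let $(z,w)$ be a generic point of $X$ and let $K$ be the algebraic closure of $\C(z)$. Choose a smooth projective model $\bar W$ of $K(w)$ over $K$ as in Section 3, on which $(w^m)_{m\in M}$ defines a morphism to projective space. Fibrewise normality is the hypothesis of Proposition~\ref{nonvan}.

Let $x\in\bar W$. Choose $m\in M$ such that $w^{m'-m}$ is regular at $x$ for all $m'\in M$. Then $D(\xi)\ge0$ near $x$ for all $\xi\in\Pi-m$. By Lemma~\ref{B}(i), every factor in (\ref{bez}) lies in $\B_x$. Modulo the ideal generated by the $t_j-z_j$,
$$e^{-m\cdot t}P_i(t,e^t)=\sum_{m'}p_{im'}(t)w^{m'-m}\equiv w^{-m}P_i(z,w)=0.$$
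So this ideal contains $q(z)^l$, which is a non-zero element of $K$. As $x$ was arbitrary, this contradicts Proposition~\ref{nonvan}. \qed

\section{Solutions up to torsion}

Fix an irreducible $X\subseteq G$ of dimension $r\ge n$, a number $\lambda\in\C^\times$ and a cube $\Theta\subseteq\R^n$.

\nt For $g\in G$ and $\epsilon>0$, let $B(g,\epsilon)$ be the set of $\theta\in\Theta$ such that

(a) $\eta_X\bigl(g\cdot(s,e^{s+\lambda\theta})\bigr)<\epsilon$ for some $s\in\C^n$ with $|s|\le1$, and

(b) $g\cdot(s,e^{s+\lambda\theta})\notin X$ for all $s$ with $|s|\le2$.

\begin{Lemm}\label{vol}
There are $C,\gamma>0$ such that $B(g,\epsilon)$ has volume at most $C\epsilon^\gamma$ for all $g$ and $\epsilon$.
\end{Lemm}
\pf The family is definable in $\R_{\rm an}$. Let $\rho(\epsilon)$ be the supremum of the radii of the balls contained in some $B(g,\epsilon)$. By (B) it is enough to show that $\rho(\epsilon)\to0$ as $\epsilon\to0$.

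If not, there are $g_k\in G$, $\epsilon_k\to0$ and a ball contained in all the $B(g_k,\epsilon_k)$. We may assume that the closures of the $g_k^{-1}X$ converge to a cycle $X_\infty$. By (a), for each $\theta$ in the ball $X_\infty$ contains a point $(s,e^{s+\lambda\theta})$ with $|s|\le1$. By Lemma~\ref{thin} we can choose $\theta$ so that $X_\infty\cap\Gamma_u$, with $u=e^{\lambda\theta}$, has dimension $r-n$ at this point. By (C), $g_k^{-1}X$ meets $\Gamma_u$ nearby for large $k$. This contradicts (b). \qed

\begin{Theo}\label{torsion}
Let $X$ be fibrewise normal; for instance $X=V\times W$ with $(V,W)$ a normal pair.

(i) For each $\lambda\in\C^\times$ and almost all $\theta\in\R^n$, the variety $X$ meets $\Gamma_u$ with $u=e^{\lambda\theta}$.

(ii) For each non-discrete subgroup $H$ of $\C^\times$, the points $(z,ue^z)\in X$ with $u\in H^n$ are Zariski dense in $X$.
\end{Theo}
\pf (i) Take a lattice in $\C^n$ such that the unit balls around its points $p$ cover $\C^n$. Fix $N$ with $N\gamma>2n$. By Lemma~\ref{vol}, the set
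$$B_c=\bigcup_pB\bigl((p,e^p),\,c(1+|p|)^{-N}\bigr)$$
has volume $O(c^\gamma)$. So almost every $\theta\in\Theta$ lies outside $B_c$ for some $c>0$. Take such a $\theta$, put $u=e^{\lambda\theta}$, and suppose that $X\cap\Gamma_u=\emptyset$. Then (b) holds for every $g=(p,e^p)$, so (a) fails. Hence
$$\eta_X(t,ue^t)\ge c'(1+|t|)^{-N}\quad\mbox{for all }t.$$
This contradicts Proposition~\ref{approx} for the fibrewise normal variety $(0,u)^{-1}X$ and $q=1$. The cube $\Theta$ was arbitrary, so (i) follows.

(ii) The closure of $H$ contains $e^{\lambda\R}$ for some $\lambda\ne0$. Let $Z\subsetneq X$ be a subvariety. Apply (i), and Lemma~\ref{thin} to both $X$ and $Z$. We get $u=e^{\lambda\theta}$ such that $X\cap\Gamma_u$ is non-empty of dimension $r-n$, while $Z\cap\Gamma_u$ is empty or of smaller dimension. So $X\setminus Z$ meets $\Gamma_u$. By (C) it meets $\Gamma_{u'}$ for all $u'$ near $u$, and some such $u'$ lies in $H^n$. \qed

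\begin{Cor}
If $(V,W)$ is a normal pair, then $\exp(mV)$ meets $\{w^m:w\in W\}$ for all sufficiently large integers $m$.
\end{Cor}
\pf Take $\lambda=i$ in the proof of (ii). For large $m$ we can choose $u'$ with $u'^m=1$. \qed

\rem Freeness is not assumed in Theorem~\ref{torsion}, and without it `almost all' cannot be replaced by `all'. The normal pair $V=\{z_2=0\}$, $W=\{w_1+w_2=1\}$ has no solution when $u_2=1$.

\section{Exact solutions}

\df A point $z_0\in\C^n$ is {\bf regular} for $X$ if for every $\rho\in(0,1]$ there is $\epsilon>0$ with the following property. Whenever $g=(z,w)\in G$ satisfies $|z-z_0|<\epsilon$ and $\eta_X(g)<\epsilon$, we have $g\cdot(s,e^s)\in X$ for some $s$ with $|s|<\rho$.

\begin{Lemm}\label{reg}
Let $X$ be irreducible of dimension $n$, with non-degenerate additive projection $V$. Then the irregular points lie in a proper subvariety of $V$.
\end{Lemm}
\pf Put $a=\dim V$ and $d=n-a$. For each set $I$ of $d+1$ indices choose a non-trivial relation $\sum_mf_{I,m}(z)w_I^m=0$ on $X$, with no coefficient vanishing identically on $V$. We first show that an irregular point $z_0$ lies in $V$ and satisfies one of the following.

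(1) Some $f_{I,m}$ vanishes at $z_0$.

(2) For some $U$, the fibre of $V\to V_U$ has dimension greater than $\max(0,a-\dim U)$ at $z_0$.

Take $\rho$ and $g_k=(z_k,w_k)$ witnessing irregularity, with $z_k\to z_0$ and $\eta_X(g_k)\to0$. We may assume that the closures of the $g_k^{-1}X$ converge to a cycle $X_\infty$. It contains ${\bf 1}$, and its part in $G$ lies over $V-z_0$. In particular $z_0\in V$. By (C), ${\bf 1}$ is not an isolated point of $X_\infty\cap\Gamma$. So there is a non-constant holomorphic germ $\gamma:(\C,0)\to(\C^n,0)$ with $(\gamma,e^\gamma)$ in $X_\infty$. Let $U$ be the space of rational linear forms vanishing on $\gamma$, and put $l=n-\dim U$.

Suppose that (1) and (2) fail. The germ $z_0+\gamma$ lies in a fibre of $V\to V_U$, so $1\le\trd(\gamma/\C)\le a-\dim U$. Next, translate the relation for $I$ by $g_k$, divide by $\max_m|w_{k,I}^m|$, and pass to a subsequential limit. We obtain
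$$\sum_m\kappa_m\,f_{I,m}(z_0+\gamma)\,e^{m\cdot\gamma_I}=0,\qquad\max_m|\kappa_m|=1.$$
These relations are non-trivial, so $\trd(e^\gamma/\C(\gamma))\le d$. Therefore $\trd(\gamma,e^\gamma/\C)\le a-\dim U+d=l$, contrary to (A).

By non-degeneracy, (1) and (2) define countably many proper subvarieties of $V$. The set of irregular points is definable in $\R_{\rm an}$, so it is a finite union of connected analytic manifolds. By Baire's theorem each of these manifolds lies in one of the subvarieties. \qed

\begin{Theo}\label{exact}
Let $X\subseteq G_n$ be irreducible of dimension at least $n$, with non-degenerate additive projection $V$. Then $X\cap\Gamma$ is non-empty, and its projection is Zariski dense in $V$.
\end{Theo}
\pf Cutting by general hyperplanes, we may assume that $\dim X=n$ without changing $V$. Put $a=\dim V$. Then $X$ is fibrewise normal. Indeed, if $\dim U\le a$ then $\trd(z_U/\C)=\dim U$. If $\dim U>a$ then $\trd(z_U/\C)=a$ and
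$$\trd(w_U/\C(z))\ge(n-a)-(n-\dim U)=\dim U-a.$$

Suppose that the conclusion fails. By Lemma~\ref{reg} there is a polynomial $q$, not identically zero on $V$, which vanishes on the irregular points and on the projection of $X\cap\Gamma$. Let $Y$ be the set of $g=(z,w)\in G$ such that $q(z+s)=0$ whenever $|s|\le1$ and $g\cdot(s,e^s)\in X$. It contains $\Gamma$ and is definable in $\R_{\rm an}$.

For each $T\ge1$, the infimum of $\eta_X$ on
$$\{(z,w)\in Y:\ |z|\le T,\ |q(z)|\ge1/T\}$$
is positive. Otherwise a minimising sequence would have its $z$-coordinates accumulating at an irregular point where $q\neq0$. By (B) the infimum is at least $cT^{-N}$. Taking $T=1+|t|+1/|q(t)|$, we get
$$\eta_X(t,e^t)\ge c'|q(t)|^{N'}(1+|t|)^{-N''}$$
for all $t$, with $N'$ a positive integer. This contradicts Proposition~\ref{approx}. \qed

For $n=3$ it remains to treat cylinders. This needs density in $X$ itself when $n=2$.

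\begin{Prop}\label{dense}
Let $X\subseteq G_2$ be a free irreducible surface whose additive projection $V$ is a curve. Then $X\cap\Gamma$ is Zariski dense in $X$.
\end{Prop}
\pf Over $\C(V)$ the surface is given by an irreducible Laurent polynomial $F=\sum f_mw^m$, and we may assume that $f_0\ne0$. Choose a place of $V$ at which some of the $m\cdot z$ with $f_m\neq0$ have a pole. Let $\rho$ be the largest order of these poles, and let $1/\tau$ be a local parameter. After a change of coordinates in ${\rm GL}_2(\Z)$, the function $z_1$ has a pole of order $\rho$.

Group the terms of $\Phi(\tau)=F(z,e^z)$ by the principal parts of their exponents:
$$\Phi=g_1e^{p_1}+\dots+g_se^{p_s}.$$
The $p_j$ are distinct polynomials in $\tau$ without constant term. One of them is zero, and their largest degree is $\rho$. The $g_j$ are meromorphic at infinity, and non-zero by (A). The Wronskian of the $s$ terms is not zero, so each term is a linear combination of $\Phi,\Phi',\dots,\Phi^{(s-1)}$ with coefficients meromorphic at infinity. Hence distant zeros of $\Phi$ have multiplicity less than $s$. By the lemma on the logarithmic derivative, the mean of $\log|\Phi|$ on $|\tau|=R$ is at least that of $\max_j\re p_j$, up to $O(\log R)$. So it is at least $cR^\rho$. By Jensen's formula, the number of distinct zeros with $|\tau|\le R$ is not $o(R^\rho)$.

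Suppose that $X\cap\Gamma$ lies on finitely many curves. Then the same lower bound holds on one branch of one curve $Z\subseteq X$, on which $w_1,w_2$ are Puiseux series in $1/\tau$. On sectors of this branch put
$$\zeta_j=\log w_j,\qquad k_j=(z_j-\zeta_j)/2\pi i.$$
The points of $\Gamma$ are those where $k_1,k_2\in\Z$. Since $k_1$ is asymptotic to a multiple of $\tau^\rho$, it is real only along finitely many arcs. Near each arc $k_2=\phi(k_1)$, with $\phi$ holomorphic and of polynomial growth in a sector around a real half-line. For one of the arcs, $\phi$ takes integer values on a set of integers of positive upper density.

By Cauchy's estimates $\phi^{(N)}\to0$ on the half-line for some $N$. The set contains infinitely many $(N+1)$-tuples of bounded diameter. The divided differences of $\phi$ at these tuples are rationals with bounded denominators, and they tend to zero. So they vanish eventually, and $\re\phi^{(N)}$ and ${\rm Im}\,\phi^{(N)}$ have arbitrarily distant zeros. These functions are definable in $\R_{\rm an,exp}$, so they vanish identically. Thus $\phi$ is a polynomial, with rational coefficients, and on the branch
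\begin{equation}\label{poly}
z_2-\zeta_2=2\pi i\,\phi\bigl((z_1-\zeta_1)/2\pi i\bigr).
\end{equation}

Suppose that $w_1$ is non-constant on $Z$. Then $\zeta_1$ is transcendental over $\C(Z)$, and $\trd(\zeta,w/\C)\le2$ by (\ref{poly}). By (A), $\zeta_2=b\zeta_1+c$ with $b\in\Q$ and $c\in\C$. Now (\ref{poly}) is a polynomial identity in $\zeta_1$ over $\C(Z)$. Substituting $z_1$ for $\zeta_1$ shows that $z_2-bz_1$ is constant, against freeness.

So $w_1$ is a constant $c$ on $Z$. Then $\zeta_2\in\C(Z)$, and $\zeta_2$ is constant by (A). Thus $z_2$ is a polynomial in $z_1$, of degree at least $2$ by freeness, and it has a pole of order greater than $\rho$. Hence $F$ does not involve $w_2$. As $F$ is irreducible and vanishes at $w_1=c$, we have $w_1=c$ on $X$, again against freeness. \qed

\begin{Theo}\label{three}
For $n\le3$, every free and rotund irreducible variety $X\subseteq G_n$ meets $\Gamma$.
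\end{Theo}
\pf If the additive projection $V$ is non-degenerate, apply Theorem~\ref{exact}. By freeness, the only other case is $n=3$ and, after a change of coordinates in ${\rm GL}_3(\Z)$, $V=V'\times\C$ with $V'$ a curve. Let $X'$ be the closure of the projection of $X$ to $G_2$. It is free, of dimension $2$ or $3$. The set $X'\cap\Gamma$ is Zariski dense in $X'$. This is Proposition~\ref{dense} if $\dim X'=2$, and follows from (A) if $X'=V'\times(\C^\times)^2$.

Suppose that $\dim X>\dim X'$. Then the fibre of $X$ over some point of $X'\cap\Gamma$ is a subvariety of $G_1$ of positive dimension. It meets $\Gamma$ by Theorem~\ref{exact}, and we are done.

Otherwise $X'=V'\times(\C^\times)^2$, and $\C(X)$ is finite over $\C(X')$. Choose a finite map $\tau:V'\to\C$. By (A), the substitution $w_1=e^{z_1}$, $w_2=e^{z_2}$ embeds $\C(X')$ in the field of meromorphic functions on the normalisation of $V'$. This extends to an embedding of $\C(X)$ in the meromorphic functions on a connected Riemann surface $\Sigma$, finite of some degree $\nu$ over the $\tau$-plane. The elements of $\C(X)$ become algebroid functions of finite order. Let $E\subseteq\Sigma$ consist of the ramification points, the poles of $z_3$, and the zeros and poles of $w_3$. It is discrete, and its counting function has finite order.

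Suppose that $X\cap\Gamma=\emptyset$. Then $e^{z_3}/w_3$ omits $0,1,\infty$ outside $E$. By Picard's theorem $z_3$ has no poles. The second main theorem on finite coverings [N] bounds the characteristic of a function by the counting functions of three of its values and of the ramification, up to the usual error term. So $e^{z_3}/w_3$ has finite order, and so does $e^{z_3}$. Thus for some $N$ we have $\re z_3\le R^N$ over $|\tau|\le R$, for all large $R$.

The sum of $\log(2R^N-z_3)$ over the $\nu$ sheets is holomorphic on $|\tau|<R$, with imaginary part bounded by $\nu\pi/2$. By the Borel--Carath\'eodory inequality it is $\nu N\log R+O(1)$ on $|\tau|\le R/2$. Each summand has real part at least $N\log R$, so $z_3=O(R^N)$ there. Hence $z_3$ is algebraic over $\C(\tau)$, contrary to $\dim V=2$. \qed

\section{Quasi-minimality}

\df Let $\mu$ be the group of roots of unity. $\C^{(2)}_\mu$ is the structure consisting of two copies of the complex field and the relation $w\in\mu e^z$ between an element $z$ of the first and an element $w$ of the second.

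\medskip
Call a subfield $k\subseteq\C$ {\bf closed} if it is algebraically closed, closed under $\exp$ and all branches of $\log$, and
$$\trd(x,e^x/k)>\dim_\Q(x/k)$$
for every finite tuple $x$ not contained in $k$. Every countable set lies in a countable closed field, by [K1] and [Z2, Lemma 5.12]. Fix a countable closed field $k$.

\nt The letter $Y$ denotes $\Q$-subspaces of $\C$ containing $k$, with $Y/k$ of finite dimension. We use the predimension of [Z1], relative to $k$:
$$\delta(Y)=\trd(Y/k)+\trd(e^Y/k)-\dim_\Q(Y/k).$$
It is submodular, and $\delta(Y)\ge1$ unless $Y=k$. We call $Y$ {\bf strong} if $\delta(Y_1)\ge\delta(Y)$ for all $Y_1\supseteq Y$. Every $Y$ lies in a strong space.

\df A {\bf match} between strong spaces $Y$ and $Y'$ is a pair of field isomorphisms over $k$,
$$\phi:\acl k(Y)\to\acl k(Y'),\qquad\psi:\acl k(e^Y)\to\acl k(e^{Y'}),$$
such that $\phi(Y)=Y'$ and $\psi(e^x)\in\mu e^{\phi(x)}$ for all $x\in Y$. It is enough to check the last condition on a basis of $Y$ modulo $k$.

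\medskip
We need the weak form of the conjecture on intersections with tori, which is a theorem ([P], [Z3], [BMZ]), in the following form.

\medskip
(D) Let $\tilde W\subseteq(\C^\times)^N$ be irreducible. There is a finite set ${\cal U}$ of subspaces of $\Q^N$ with the following property. Let $T\subseteq\tilde W$ be irreducible, and let $U$ be the largest subspace with $w_U$ constant on $T$. Then there are $U_0\in{\cal U}$ with $U_0\subseteq U$ and an irreducible $T_0$ with $T\subseteq T_0\subseteq\tilde W$, such that $w_{U_0}$ is constant on $T_0$ and
$$\dim T_0-\dim T\ge\dim U-\dim U_0.$$

\begin{Lemm}\label{ext}
A match between $Y$ and $Y'$ extends to any strong space $Y_1\supseteq Y$.
\end{Lemm}
\pf We may assume that $Y_1\ne Y$ and that no strong space lies strictly between them. Note that $\delta(Y')=\delta(Y)$.

\medskip
Case 1: $\delta(Y_1)>\delta(Y)$. Then $\delta(Y_2)>\delta(Y)$ whenever $Y\subsetneq Y_2\subseteq Y_1$. Take $a\in Y_1\setminus Y$, so that $\delta(Y+\Q a)=\delta(Y)+1$. For $Y_3\supseteq Y+\Q a$, submodularity gives $\delta(Y_3)\ge\delta(Y_3\cap Y_1)\ge\delta(Y)+1$. So $Y+\Q a$ is strong and equals $Y_1$. Moreover $a$ is transcendental over $k(Y)$, and $e^a$ over $k(e^Y)$.

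Choose $a'$ outside a countable closed field $k'\supseteq Y'$. For $Y_3\supseteq Y'+\Q a'$ we have
$$\delta(Y_3)\ge\delta(Y_3\cap k')+1\ge\delta(Y')+1.$$
So $Y'+\Q a'$ is strong, and we extend the match by $a\mapsto a'$, $e^a\mapsto e^{a'}$.

\medskip
Case 2: $\delta(Y_1)=\delta(Y)$. Let $x$ be a basis of $Y/k$, let $a=(a_1,\dots,a_n)$ be a basis of $Y_1/Y$, and let $N=\dim_\Q(Y_1/k)$. Put $x'=\phi(x)$ and $y'=\psi(e^x)$. The loci of $a$ over $\acl k(Y)$ and of $e^a$ over $\acl k(e^Y)$ form a normal pair, because $Y$ is strong. Their images under $\phi$ and $\psi$ form a normal pair $(V,W)$.

Let $\tilde V$ and $\tilde W$ be the loci of $(x,a)$ and $(e^x,e^a)$ over $k$. Since $k$ is closed,
\begin{equation}\label{strict}
\dim\tilde V_U\ge1,\qquad\dim\tilde V_U+\dim\tilde W_U>\dim U\qquad\mbox{for }0\ne U\subseteq\Q^N.
\end{equation}
Take ${\cal U}$ from (D). On dense open subsets of $\tilde V$ and $\tilde W$, defined over $k$, the fibres of $\tilde V\to\tilde V_{U_0}$ and $\tilde W\to\tilde W_{U_0}$ have the generic dimension for all $U_0\in{\cal U}$. By Theorem~\ref{torsion}(ii) there are $a'\in V$ and $b'\in W$, with $b'\in\mu^ne^{a'}$, such that $(x',a')$ and $(y',b')$ lie in these open sets. Let $S\subseteq\tilde V$ and $T\subseteq\tilde W$ be the loci of these two tuples over $k$, and let $Y_1'$ be the span of $Y'$ and $a'$.

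Let $U$ be the space of rational linear relations modulo $k$ satisfied by $(x',a')$. As $k$ is closed, $U$ is also the largest subspace with $w_U$ constant on $T$. We have
$$\delta(Y_1')=\dim S+\dim T-N+\dim U,\qquad\delta(Y')=\dim\tilde V+\dim\tilde W-N.$$
Since $Y'$ is strong, it follows that
\begin{equation}\label{codim}
(\dim\tilde V-\dim S)+(\dim\tilde W-\dim T)\le\dim U.
\end{equation}
Suppose that $U\neq0$, and take $U_0$ from (D). By the choice of the open sets and by (\ref{strict}),
$$\dim\tilde V-\dim S\ge\max(1,\dim\tilde V_{U_0}),$$
$$\dim\tilde W-\dim T\ge\dim\tilde W_{U_0}+\dim U-\dim U_0.$$
The sum of the right sides exceeds $\dim U$, clearly if $U_0=0$ and by (\ref{strict}) otherwise. This contradicts (\ref{codim}).

So $U=0$, and (\ref{codim}) gives $S=\tilde V$ and $T=\tilde W$. Thus $a'$ is generic in $V$ over $\acl k(Y')$, and $b'$ is generic in $W$ over $\acl k(e^{Y'})$. Also $\delta(Y_1')=\delta(Y')$, so $Y_1'$ is strong. We extend the match by $a\mapsto a'$, $e^a\mapsto b'$. \qed

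\begin{Theo}\label{qm}
Every subset of either sort of $\C^{(2)}_\mu$ which is definable with parameters is countable or has countable complement.
\end{Theo}
\pf Choose $k$ containing the parameters, and treat the field operations as relations. A match restricts to a partial isomorphism of $\C^{(2)}_\mu$, defined on $Y$ in the first sort and on $e^Y\cup\{0\}$ in the second. Indeed $e^{x_2}\in\mu e^{x_1}$ means $x_1-x_2\in2\pi i\Q$, and $2\pi i\Q\subseteq k$. Inverses of matches are matches. So by Lemma~\ref{ext} these partial isomorphisms form a back-and-forth system, and they preserve all formulas.

Let $a,a'\notin k$. The spaces $k+\Q a$ and $k+\Q a'$ have $\delta=1$, so they are strong, and there is a match with $\phi(a)=a'$ and $\psi(e^a)=e^{a'}$. Hence in each sort all the elements outside $k$ have the same type over $k$. A set definable over $k$ therefore lies in $k$ or contains the complement of $k$. \qed

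\bigskip
\noindent{\bf References}

\begin{description}
\item[{[AKM]}] V.~Aslanyan, J.~Kirby, V.~Mantova, {\em A geometric approach to some systems of exponential equations}, IMRN (2023); arXiv:2105.12679.
\item[{[As]}] V.~Aslanyan, {\em Modular Existential Closedness}, arXiv:2610.35409.
\item[{[Ax]}] J.~Ax, {\em On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.
\item[{[BK]}] M.~Bays, J.~Kirby, {\em Pseudo-exponential maps, variants, and quasiminimality}, Algebra Number Theory 12 (2018), 493--549.
\item[{[BM]}] W.~D.~Brownawell, D.~Masser, {\em Zero estimates with moving targets}, J. London Math. Soc. 95 (2017), 441--454.
\item[{[BMZ]}] E.~Bombieri, D.~Masser, U.~Zannier, {\em Anomalous subvarieties: structure theorems and applications}, IMRN (2007).
\item[{[BY]}] C.~Berenstein, A.~Yger, {\em Ideals generated by exponential-polynomials}, Adv. Math. 60 (1986), 1--80.
\item[{[C]}] E.~Chirka, {\em Complex Analytic Sets}, Kluwer, 1989.
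\item[{[DM]}] L.~van den Dries, C.~Miller, {\em Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.
\item[{[EV]}] H.~Esnault, E.~Viehweg, {\em Lectures on Vanishing Theorems}, Birkh\"auser, 1992.
\item[{[FLTZ]}] B.~Fang, C.-C.~Liu, D.~Treumann, E.~Zaslow, {\em A categorification of Morelli's theorem}, Invent. Math. 186 (2011), 79--114.
\item[{[G]}] F.~Gallinaro, {\em Exponential sums equations and tropical geometry}, Selecta Math. 29 (2023); arXiv:2203.13767.
\item[{[GK]}] F.~Gallinaro, J.~Kirby, {\em Quasiminimality of complex powers}, Forum Math. Sigma 12 (2024), e123.
\item[{[GL]}] M.~Green, R.~Lazarsfeld, {\em Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. 90 (1987), 389--407.
\item[{[H]}] L.~H\"ormander, {\em The Analysis of Linear Partial Differential Operators I}, Springer, 1990.
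\item[{[K1]}] J.~Kirby, {\em Exponential algebraicity in exponential fields}, Bull. London Math. Soc. 42 (2010), 879--890.
\item[{[K2]}] J.~Kirby, {\em Blurred complex exponentiation}, Selecta Math. 25 (2019); arXiv:1705.04574.
\item[{[L]}] R.~Lazarsfeld, {\em Positivity in Algebraic Geometry II}, Springer, 2004.
\item[{[M]}] B.~Malgrange, {\em Ideals of Differentiable Functions}, Oxford University Press, 1966.
\item[{[MM]}] V.~Mantova, D.~Masser, {\em Polynomial-exponential equations -- some new cases of solvability}, Proc. London Math. Soc. 129 (2024); arXiv:2303.05592.
\item[{[N]}] J.~Noguchi, {\em Meromorphic mappings of a covering space over $\C^m$ into a projective variety and defect relations}, Hiroshima Math. J. 6 (1976), 265--280.
\item[{[P]}] B.~Poizat, {\em L'\'egalit\'e au cube}, J. Symbolic Logic 66 (2001), 1647--1676.
\item[{[S]}] H.~Skoda, {\em Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972), 545--579.
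\item[{[YC]}] Y.~Yomdin, G.~Comte, {\em Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\item[{[Z1]}] B.~Zilber, {\em Fields with pseudo-exponentiation}, arXiv preprint, December 2000.
\item[{[Z2]}] B.~Zilber, {\em Pseudo-exponentiation on algebraically closed fields of characteristic zero}, Ann. Pure Appl. Logic 132 (2005), 67--95.
\item[{[Z3]}] B.~Zilber, {\em Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. 65 (2002), 27--44.
\end{description}

\end{document}
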